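\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title[Descartes' equation in primes]{Descartes' circle equation in primes: congruence classes and saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Descartes' equation for the curvatures of four mutually tangent circles in primes, up to the factors forced by congruences at $2$ and $3$. For example, infinitely many such configurations have curvatures $p_1,2p_2,2p_3,3p_4$ with all four $p_j$ prime. The primes may be taken from any admissible congruence classes and real intervals, and our lower bound for the number of solutions is within a power of the logarithm of the expected order. It follows that the set of all primitive Descartes quadruples has saturation number $4$, and that infinitely many Apollonian circle packings have a root quadruple of the form $(-p_1,2p_2,2p_3,3p_4)$.
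\end{abstract}

\maketitle

\section{Introduction}

The oriented curvatures of four mutually tangent circles satisfy
\begin{equation}\label{eq:descartes}
2(x_1^2+x_2^2+x_3^2+x_4^2)=(x_1+x_2+x_3+x_4)^2 .
\end{equation}
A real solution with positive sum is called a \emph{Descartes quadruple}. It is \emph{primitive} if its entries are integers with no common factor. Our main result produces Descartes quadruples in which every entry is a fixed multiple of a prime.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k_1,\dots,k_4$ be non-zero integers, let $m\ge 1$ and $\ell_1,\dots,\ell_4$ be integers, and let $I_1,\dots,I_4\subset(-1,1)$ be open intervals with $k_jI_j\subset(0,\infty)$. Assume that
\begin{enumerate}
\item[(i)] $I_1\times\dots\times I_4$ contains a Descartes quadruple;
\item[(ii)] for every $M\ge1$ there are integers $y_j\equiv\ell_j\pmod m$, of any sign and coprime to $M$, such that $(k_1y_1,\dots,k_4y_4)$ is a primitive Descartes quadruple.
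\end{enumerate}
Then, for all large $N$, there are at least
\[
\frac{N^2}{(\log N)^{C}}
\]
Descartes quadruples $(k_1p_1,\dots,k_4p_4)$ with $p_j$ prime, $p_j\equiv \ell_j\pmod m$ and $k_jp_j\in NI_j$.
\end{theorem}

The expected order of magnitude is $N^2/(\log N)^4$. We do not obtain this exponent.

The study of tangent circles with prime curvatures began with Sarnak \cite{Sar07}. He obtained infinitely many tangent \emph{pairs} in every primitive Apollonian packing from Iwaniec's work on primes represented by shifted binary quadratic forms \cite{Iwa72}. The version of Iwaniec's theorem needed there, with primitive representations and with congruence conditions, was proved by Fuchs, Hsu, Rickards, Schindler and Stange \cite{FHRSS25}. That method stops at two circles, because the circles tangent to a given pair have as curvatures the values of a quadratic polynomial in one variable. For all four curvatures, the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS10} gives almost primes; see \cite{Fuc13}.

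Known results on quadratic equations in primes do not cover \eqref{eq:descartes}. Zhao \cite{Zha16} treats forms in nine variables, Green \cite{Gre25} generic forms in eight, and Pei \cite{Pei26} generic forms in seven. The form in \eqref{eq:descartes} has off-diagonal rank one, and for such forms Dobrowolski \cite{Dob26} requires six variables. For sums of squares, Hua \cite{Hua38} needs five primes, and the case of four is the subject of the recent preprint \cite{Squ26}, which draws on the same uniformity estimates as we do. A sum of four squares splits into two binary forms in separate variables, whereas every pair of variables interacts in \eqref{eq:descartes}. Finally, the projective quadric \eqref{eq:descartes} contains no real line, so it has no linear family of solutions to which \cite{GT10} would apply.

\subsection{Methods}

Descartes quadruples are parametrized by two Gaussian integers $z$ and $u$. Once $|z|$ is fixed, $x_3$ depends only on the point $u$, $x_4$ only on the point $u+2z$, and $x_1,x_2$ only on the oriented line through these two points. We restrict to those $z$ for which $|z|^2$ has many small prime factors $\equiv1\pmod 4$, so that $z$ has many integral rotations. This device goes back to Erd\H{o}s \cite{Erd37,Erd46}. Our count is then a sum over the edges of a unit distance graph, in which $x_3,x_4$ are attached to vertices and $x_1,x_2$ to edges.

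Three applications of the Cauchy--Schwarz inequality remove the weights on the vertices and leave an average over cycles of length eight. This step is in the spirit of the results of Chung and Conlon on cycles in subgraphs of the hypercube \cite{Chu92,Con10}. A second family of rotations turns the average over cycles into an average over linear patterns. All the coefficients which arise are of size $\exp((\log N)^{c})$, so that we can use the Gowers uniformity of the primes in the strong form due to Leng \cite{Len23} and Leng, Sah and Sawhney \cite{LSS24}. Quasi-polynomial bounds for Gowers norms were applied to a quadratic problem about primes by Green and Sawhney \cite{GS24}; see also \cite{AW26}. We replace the primes by sieve models two at a time, and finish with the fundamental lemma.

\subsection{Local conditions}

If $\gcd(k_1,\dots,k_4)=1$, then (i) and (ii) are also necessary for the conclusion of Theorem~\ref{thm:main}, since a quadruple with large $p_j$, not all equal, is primitive. Condition (ii) asks slightly more than solubility of congruences. For instance, $(1,-2,-2,-3)$ satisfies \eqref{eq:descartes}, but no primitive Descartes quadruple is congruent to it modulo $4$, because $x_1+x_2$ is a sum of two squares by Lemma~\ref{lem:param}.

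The factors $k_j$ cannot be dispensed with. A primitive Descartes quadruple has two even entries and an entry divisible by $3$ \cite{GLMWY03}, so $12$ always divides $x_1x_2x_3x_4$.

\subsection{Application to Apollonian packings}

Each integral Apollonian packing is determined by its \emph{root quadruple}, the unique Descartes quadruple in it with $x_1\le0\le x_2\le x_3\le x_4\le x_1+x_2+x_3$ \cite{GLMWY03}. Following \cite{BGS10}, the \emph{saturation number} of a set of primitive Descartes quadruples is the least $r$ such that the members for which $x_1x_2x_3x_4/12$ has at most $r$ prime factors, counted with multiplicity, are Zariski dense in the cone \eqref{eq:descartes}.

\begin{theorem}\label{thm:app}
Let $N$ be large, and let $p_1,\dots,p_4$ denote primes below $N$.
\begin{enumerate}
\item At least $N^2/(\log N)^C$ quadruples $(p_1,2p_2,2p_3,3p_4)$ are the curvatures of four externally tangent circles.
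\item At least $N^2/(\log N)^C$ primitive Apollonian packings have a root quadruple of the form $(-p_1,2p_2,2p_3,3p_4)$.
\item The set of all primitive Descartes quadruples has saturation number $4$.
\end{enumerate}
\end{theorem}

The packing varies with the quadruple in these statements. Whether a single packing contains infinitely many such quadruples remains open.

\subsection{Paper structure}

Section~\ref{sec:prelim} records the parametrization and the results we quote. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, apart from one lemma about residue classes. That lemma and Theorem~\ref{thm:app} are proved in Section~\ref{sec:local}.

\section{Parametrization and models for the primes}\label{sec:prelim}

For $z,w\in\CC$ write $[z,w]=\operatorname{Im}(\bar zw)$, and define $\Phi=(\Phi_1,\dots,\Phi_4)$ by
\[
\Phi_1=[z,w],\quad \Phi_2=|z|^2-[z,w],\quad \Phi_3=|w|^2-[z,w],\quad \Phi_4=|z+w|^2-[z,w].
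\]
We shall use two changes of variable. With $u=2w-iz$,
\begin{equation}\label{eq:u}
\begin{aligned}
2\Phi_1&=|z|^2+[z,u], & 2\Phi_2&=|z|^2-[z,u],\\
4\Phi_3&=|u|^2-|z|^2, & 4\Phi_4&=|u+2z|^2-|z|^2.
\end{aligned}
\end{equation}
With $(\gamma,\delta)=(z+(1+i)w,-w)$, which is a bijection of $\ZZ[i]^2$,
\begin{equation}\label{eq:gamma}
\Phi_3=[\gamma,\delta],\qquad \Phi_4=|\gamma|^2-[\gamma,\delta].
\end{equation}
The next lemma is well known; compare \cite{Sta16}.

\begin{lemma}\label{lem:param}
The Descartes quadruples are the vectors $\Phi(z,w)$ with $(z,w)\in\CC^2\setminus\{0\}$. For a primitive quadruple one can take $z,w\in\ZZ[i]$.
\end{lemma}

\begin{proof}
Put $\mu=(x_4-x_1-x_2-x_3)/2$ and
\[
\mathcal H=\begin{pmatrix}x_1+x_2&\mu+ix_1\\ \mu-ix_1&x_1+x_3\end{pmatrix}.
\]
Then \eqref{eq:descartes} says that $\det\mathcal H=0$, and $x=\Phi(z,w)$ says that $\mathcal H=(\bar z,\bar w)^T(z,w)$. Thus $\Phi(z,w)$ solves \eqref{eq:descartes}, and its sum is $|z|^2+|\gamma|^2>0$. Conversely, \eqref{eq:descartes} can be written as $2(x_1+x_2)(x_3+x_4)=(x_1-x_2)^2+(x_3-x_4)^2$. Hence any two entries of a Descartes quadruple have non-negative sum, and $\mathcal H$ is positive semidefinite of rank one, as required.

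If $x$ is integral then so are $\mu^2$ and $\mu$. Then $\mathcal H=\lambda(\bar z,\bar w)^T(z,w)$ with coprime $z,w\in\ZZ[i]$ and rational $\lambda>0$. The entries of $(\bar z,\bar w)^T(z,w)$ generate the unit ideal, so $\lambda\in\ZZ$. Since $x=\lambda\Phi(z,w)$, primitivity forces $\lambda=1$.
\end{proof}

From now on $N$ is a large integer and $L=\log N$. Implied constants may depend on the data of Theorem~\ref{thm:main}, but exponents written $O(1)$ or $c$ are absolute. We write $\EE$ for an average and $e(t)=e^{2\pi it}$. Functions on $\ZZ$ are taken to vanish at non-integers.

For a finitely supported $g:\ZZ\to\RR$ we use the Gowers norm of order $128$, normalized at scale $N$:
\[
\|g\|^{2^{128}}=N^{-129}\sum_{n\in\ZZ,\ h\in\ZZ^{128}}\ \prod_{\iota\in\{0,1\}^{128}}g(n+\iota\cdot h).
\]
It is unchanged when $g(x)$ is replaced by $g(x/k)$ for a non-zero integer $k$.

For a function $\psi$ on $\ZZ$ or on $\ZZ[i]=\ZZ^2$, let $\|\psi\|_A$ be the infimum of the total variations of the measures $\mu$ with $\psi(x)=\int e(\xi\cdot x)\,d\mu(\xi)$. This norm is submultiplicative and dominates $|\psi|$. It is at most $d$ for a function of period $d$ bounded by $1$, it is $O(1)$ for the dilates of a fixed smooth function of compact support, and it is $O(L)$ for the indicator of a subinterval of $[1,N]$. Gowers norms are invariant under multiplication by characters, so
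\begin{equation}\label{eq:mult}
\|\psi g\|\le\|\psi\|_A\|g\|.
\end{equation}

We use three standard tools.
\begin{itemize}
\item \emph{The box inequality} \cite[Appendix B]{GT10}. Let $B$ be a real function on a product of $d$ finite sets, and let $b_j$ be bounded by $1$ and independent of the $j$th variable. Then
\begin{equation}\label{eq:box}
\big|\EE\, Bb_1\cdots b_d\big|^{2^d}\le\EE_{a^{(0)},a^{(1)}}\prod_{\iota\in\{0,1\}^d}B\big(a_1^{(\iota_1)},\dots,a_d^{(\iota_d)}\big).
\end{equation}
\item \emph{The generalized von Neumann inequality} \cite{GT10,GW10}. Let $P$ be prime, let $l_1,\dots,l_t$ be pairwise independent linear forms over $\ZZ/P\ZZ$ with $2\le t\le129$, and let $|g_j|\le1$. Then $|\EE\prod_j g_j\circ l_j|\le\min_j\|g_j\|_{U^{128}(\ZZ/P\ZZ)}$.
\item \emph{The fundamental lemma} \cite[Lemma 6.3]{IK04}. Consider a sieve problem of bounded dimension with densities $g(p)$ for $p<Y$. For $D\ge Y$ there are upper and lower bound sieve weights of level $D$, bounded by $1$, with main terms $(1+O(e^{-\log D/\log Y}))\prod_{p<Y}(1-g(p))$.
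\end{itemize}
We sieve only lattice points in convex bodies of inradius at least $N^{2/5}$, using moduli at most $N^{1/50}$. The remainder terms then save a power of $N$, and we omit them.

Let $\mathcal C_Y(n)=\prod_{p<Y}\frac p{p-1}\one_{p\nmid n}$, and put $Q=\exp(L^{1/10})$. For a small absolute $c_0>0$, there is at most one primitive real character $\chi$ of conductor $q<Q$ whose $L$-function has a real zero $\beta>1-c_0/\log Q$. If it exists, we call it \emph{exceptional} and set $\kappa(n)=1-n^{\beta-1}\chi(n)$. Otherwise we set $\kappa=1$ and $q=1$. We restrict $\mathcal C_Y$, $\kappa$, the von Mangoldt function $\Lambda$, and
\[
\vartheta(n)=(\log n)\one_{n\text{ prime}}
\]
to the interval $[1,N]$.

\begin{theorem}[{\cite[Theorem 6]{Len23}, using \cite{LSS24}; \cite[Theorem 2.5]{TT21}}]\label{thm:gowers}
There is $c_1>0$ such that
\[
\|\Lambda-\kappa\,\mathcal C_Q\|\ll\exp(-L^{c_1}),\qquad \|\kappa\,\mathcal C_Q-\mathcal C_Q\|\ll q^{-c_1}.
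\]
\end{theorem}

Fix $\eta>0$ with $9\eta<\min(c_1,1/10)$, and put $Y=\exp(L^{4\eta})$. We need a fine model and a coarse model for $\vartheta$:
\[
\vartheta^\sharp=\kappa\,\mathcal C_Q,\qquad
\vartheta^\flat=\begin{cases}\kappa\,\mathcal C_Y&\text{if }q\le\exp(L^{3\eta}),\\ \mathcal C_Y&\text{otherwise.}\end{cases}
\]
Both are non-negative and $O(L)$.

\begin{lemma}\label{lem:models}
We have $\|\vartheta-\vartheta^\sharp\|\ll\exp(-L^{9\eta})$ and $\|\vartheta-\vartheta^\flat\|\ll\exp(-cL^{3\eta})$.
\end{lemma}

\begin{proof}
Since $\|\Lambda-\vartheta\|\ll N^{-c}$, the first bound follows from Theorem~\ref{thm:gowers}.

Next expand $\|\mathcal C_Q-\mathcal C_Y\|^{2^{128}}$ as an alternating sum over the set $E\subseteq\{0,1\}^{128}$ of vertices at which $\mathcal C_Q$ is chosen. Let $\beta_p(E)$ be the mean of $\prod_{\iota\in E}\frac p{p-1}\one_{p\nmid n+\iota\cdot h}$ over $n,h$ modulo $p$, and let $\beta_p$ be its value for the full cube. The forms $n+\iota\cdot h$ are pairwise independent modulo $p$, so $\beta_p(E)=1+O(p^{-2})$. By the fundamental lemma, the mean of the term $E$ over the cubes lying in $[1,N]$ is
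\[
\prod_{p<Y}\beta_p\prod_{Y\le p<Q}\beta_p(E)+O(e^{-\sqrt L})=\prod_{p<Y}\beta_p+O(Y^{-1}).
\]
The main terms cancel, so $\|\mathcal C_Q-\mathcal C_Y\|\ll Y^{-c}$.

If $q>\exp(L^{3\eta})$, the second bound now follows from Theorem~\ref{thm:gowers}. Otherwise, partial summation gives $\|\kappa\|_A\ll qL$, and \eqref{eq:mult} gives $\|\vartheta^\sharp-\vartheta^\flat\|\ll qLY^{-c}$, which suffices.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Set-up}

Put $M=20!\,m\,|k_1k_2k_3k_4|$ and take $y_j$ as in (ii). By Lemma~\ref{lem:param} there are $z_0,w_0\in\ZZ[i]$ with $\Phi_j(z_0,w_0)=k_jy_j$. By (i) we can choose smooth functions $\phi_j:\RR\to[0,1]$, compactly supported in $I_j$, and a ball $\mathcal O\subset\CC^2$ on which every $\phi_j\circ\Phi_j$ equals $1$. For a function $\theta$ supported on $[1,N]$, define
\[
\theta_j(x)=\phi_j(x/N)\,\one_{x\equiv k_jy_j\ (\mathrm{mod}\ k_jM)}\ \theta(x/k_j)\qquad(1\le j\le4).
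\]
By \eqref{eq:mult}, $\|\theta_j\|\ll\|\theta\|$. If $\prod_j\vartheta_j(\Phi_j(z,w))\neq0$, then $\Phi(z,w)$ is one of the quadruples counted in Theorem~\ref{thm:main}.

Let
\[
J=\lceil600\log L\rceil,\qquad K=2^J\ge L^{400}.
\]
Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ with $K^2<p\le\exp(L^\eta)$. If $q>1$, we remove from $\mathcal P$ the largest prime factor of $q$. For $p\in\mathcal P$ write $p=\pi_p\bar\pi_p$ with $\pi_p\equiv1\pmod2$.

Let $W$ be a product of $4J$ distinct primes of $\mathcal P$, so that $W\le\exp(L^{2\eta})$. All our estimates are uniform in $W$. Write $W=W_0W_1W_2W_3$, where each $W_j$ has $J$ prime factors. Let $\Omega_j$ be the set of the $K$ products obtained by choosing one of $\pi_p,\bar\pi_p$ for each $p\mid W_j$. Its elements have norm $W_j$. Put $\Omega=\Omega_0\Omega_1\Omega_2\Omega_3$.

For real functions $f_1,\dots,f_4$ supported on $[-N,N]$, define
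\begin{equation}\label{eq:S}
S(f_1,f_2,f_3,f_4)=\frac W{N^2}\,\EE_{\rho\in\Omega}\sum_{\substack{\zeta,w\in\ZZ[i]\\ (\zeta,W)=1}}\ \prod_{j=1}^4f_j(\Phi_j(\rho\zeta,w)).
\end{equation}
Equivalently,
\begin{equation}\label{eq:Snu}
S(f_1,f_2,f_3,f_4)=\frac1{N^2}\sum_{z,w\in\ZZ[i]}\nu(z)\prod_{j=1}^4f_j(\Phi_j(z,w)),
\end{equation}
where $\nu(z)=W/K^4$ if exactly one of $\pi_p,\bar\pi_p$ divides $z$ for every $p\mid W$, and $\nu(z)=0$ otherwise. Only terms with $|z|^2,|w|^2\le2N$ contribute. Our goal is the bound $S(\vartheta_1,\vartheta_2,\vartheta_3,\vartheta_4)\gg1/L$.

\subsection{Circles with a common point of tangency}

Both replacement steps will end in the following estimate. In this subsection, $X\lesssim X'$ means $X\ll(HL)^{O(1)}X'$.

\begin{lemma}\label{lem:pencil}
Let $1\le r\le32$, $H\ge2$ and $1/N\le\varepsilon\le1$. Let $\lambda_1,\dots,\lambda_r$ be distinct integers and $\omega$ a non-zero Gaussian integer, all of absolute value at most $H$. Let $g_1,\dots,g_r:\ZZ\to[-1,1]$ be supported on $[-HN,HN]$, with $\min_j\|g_j\|\le\varepsilon$. For each $\gamma\in\ZZ[i]$, let $\psi_\gamma$ be a function on $\ZZ[i]$ supported on $|\delta|\le H\sqrt N$, with $\|\psi_\gamma\|_A\le H$. Then
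\[
\sum_{|\gamma|\le H\sqrt N}\Big|\sum_{\delta}\psi_\gamma(\delta)\prod_{j=1}^rg_j\big([\omega\gamma,\delta]+\lambda_j|\gamma|^2\big)\Big|\lesssim\varepsilon^{1/12}N^2.
\]
\end{lemma}

\begin{proof}
Put $R_t(n)=\prod_jg_j(n+\lambda_jt)$ and $R_t^*=\sup_\xi|\sum_nR_t(n)e(\xi n)|$. Squaring, and then applying Cauchy--Schwarz to the difference of the two variables, gives
\[
\sum_{1\le t\le H^2N}(R_t^*)^4\lesssim N\sum_{1\le t\le H^2N}\ \sum_{n,a,b}R_t(n)R_t(n+a)R_t(n+b)R_t(n+a+b).
\]
Counting the form $t$, the right side involves $4r+1\le129$ pairwise independent linear forms in $(t,n,a,b)$. Four of them, namely $t$, $n+\lambda_1t$, $n+a+\lambda_1t$ and $n+b+\lambda_1t$, form a basis over $\ZZ$. The sum is therefore unchanged if we work modulo a prime $P$ between $100H^4N$ and $200H^4N$. By the generalized von Neumann inequality, the right side is $\lesssim\varepsilon N^5$. An integer $t\geq 1$ has at most $4\tau(t)$ representations as $|\gamma|^2$, so H\"older's inequality gives
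\begin{equation}\label{eq:Rstar}
\sum_{0<|\gamma|\le H\sqrt N}R^*_{|\gamma|^2}\lesssim\varepsilon^{1/4}N^2.
\end{equation}

Now fix $\gamma\ne0$ and put $\alpha=\omega\gamma$. Let $d$ be the largest rational integer dividing $\alpha$. Write $\bar\alpha\delta=a+in$, so that $n=[\alpha,\delta]$, and $|a|\le H^3N$ on the support of $\psi_\gamma$. We keep this restriction on $a$ and expand $\psi_\gamma$ into characters. The indicator of the condition $\bar\alpha\mid a+in$ is the average of the characters $e(\xi_1a+\xi_2n)$ of $\ZZ[i]/(\bar\alpha)$. Since $1$ has order $|\alpha|^2/d$ in this group, $\xi_1$ is uniformly distributed on the multiples of $d/|\alpha|^2$ modulo $1$. The sums over $a$ and $n$ now separate. Summing the geometric series in $a$ and averaging over $\xi_1$, we find that the inner sum in the lemma is
\[
\lesssim\Big(1+\frac{dN}{|\alpha|^2}\Big)R^*_{|\gamma|^2}.
\]

Let $Z=\varepsilon^{-1/12}$. By \eqref{eq:Rstar}, the $\gamma$ with $d\le Z$ and $|\alpha|^2\ge N/Z$ contribute $\lesssim Z^2\varepsilon^{1/4}N^2$. There are $\lesssim N/Z$ other $\gamma$, including $0$, and each contributes $\lesssim N$.
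\end{proof}

\subsection{Replacing the first two primes}

The next proposition is the main step. Note that $f_3$ and $f_4$ are arbitrary.

\begin{proposition}\label{prop:first}
Let $f_1,\dots,f_4:\ZZ\to[-1,1]$ be supported on $[-N,N]$, and suppose that $\min(\|f_1\|,\|f_2\|)\le\varepsilon$, where $1/N\le\varepsilon\le1$. Then
\[
S(f_1,f_2,f_3,f_4)^{64}\ll K^{-1}+(WL)^{O(1)}\varepsilon^{1/12}.
\]
\end{proposition}

\begin{proof}
In \eqref{eq:S} write $\rho=\omega\sigma$, with $\omega\in\Omega_0$ and $\sigma=\sigma_1\sigma_2\sigma_3$, $\sigma_j\in\Omega_j$. Put
\[
W'=W_1W_2W_3,\qquad t=\sigma\zeta,\qquad s=|t|^2=W'|\zeta|^2.
\]
Let $\sum^*_\zeta$ denote $W/N$ times the sum over the $\zeta$ coprime to $W$ with $W|\zeta|^2\le2N$. It has total mass $O(1)$.

\medskip
\textit{Step 1: removing $f_3$ and $f_4$.} For fixed $t$, define
\begin{gather*}
F(u)=\one_{u\equiv it\ (\mathrm{mod}\ 2)}\,f_3\Big(\frac{|u|^2-W_0s}4\Big),\qquad F'(u)=f_4\Big(\frac{|u|^2-W_0s}4\Big),\\
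G(n)=f_1\Big(\frac{W_0s+n}2\Big)f_2\Big(\frac{W_0s-n}2\Big).
\end{gather*}
These functions do not depend on $\omega$, and $F,F'$ are supported on $|u|^2\le6N$. Since $\omega\equiv1\pmod2$, \eqref{eq:u} gives
\[
S=\sideset{}{^*}\sum_\zeta\EE_\sigma\frac{T(t)}N,\qquad T(t)=\EE_{\omega}\sum_{u\in\ZZ[i]}F(u)F'(u+2\omega t)G([\omega t,u]).
\]
Put $u'=u+2\omega t$, and note that $[\omega t,u']=[\omega t,u]$. By Cauchy--Schwarz in $u'$,
\[
T(t)^2\ll N\,\EE_{\omega,\omega'}\sum_{u'}F(u'-2\omega t)F(u'-2\omega't)\,G([\omega t,u'])\,G([\omega't,u']).
\]
For each pair $\omega,\omega'$ substitute $u'=u+2\omega t+2\omega't$. The right side becomes
\[
N\sum_u\EE_{\omega,\omega'}F(u+2\omega't)F(u+2\omega t)B_u(\omega,\omega'),
\]
where
\[
B_u(\omega,\omega')=G\big([\omega t,u]+2s[\omega,\omega']\big)\,G\big([\omega't,u]+2s[\omega',\omega]\big).
\]
Only $|u|\le6\sqrt N$ contribute, and each factor $F$ now involves just one of $\omega,\omega'$. Let $\psi\ge0$ be a fixed smooth radial function of compact support, equal to $1$ on the disc of radius $6$. By \eqref{eq:box} with $d=2$ and H\"older's inequality,
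\[
\Big(\frac{T(t)}N\Big)^8\ll\frac1N\sum_u\psi\Big(\frac u{\sqrt N}\Big)\,\EE_{\boldsymbol\omega}\prod_{j=0}^3B_u(\omega_j,\omega_{j+1}).
\]
Here $\boldsymbol\omega=(\omega_0,\dots,\omega_3)$ runs over $\Omega_0^4$, with indices taken modulo $4$. The product equals $\prod_jG_j([\omega_jt,u])$, where
\[
G_j(n)=G\big(n+2s[\omega_j,\omega_{j+1}]\big)\,G\big(n+2s[\omega_j,\omega_{j-1}]\big).
\]
The functions $G_j$ depend on $\boldsymbol\omega$ and $\zeta$, but not on $\sigma$.

Put $v=\bar\sigma u$ and $V=\sqrt{W'N}$, so that $[\omega_jt,u]=[\omega_j\zeta,v]$. Using H\"older's inequality in $\zeta$ and $\sigma$, we obtain
\begin{equation}\label{eq:step1}
S^8\ll\sideset{}{^*}\sum_\zeta\EE_{\boldsymbol\omega}\frac1{V^2}\sum_{v\in\ZZ[i]}\nu_1(v)\nu_2(v)\nu_3(v)\Psi(v),
\end{equation}
where
\[
\nu_j(v)=W_j\,\EE_{\sigma_j\in\Omega_j}\one_{\bar\sigma_j\mid v},\qquad\Psi(v)=\psi(v/V)\prod_{j=0}^3G_j([\omega_j\zeta,v]).
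\]

\medskip
\textit{Step 2: removing $G_1$, $G_2$ and $G_3$.} Fix $\zeta$ and $\boldsymbol\omega$. For $j=1,2,3$ put
\[
a_j=\omega_j\zeta\,W'/W_j.
\]
Translation by $a_j$ preserves $[\omega_j\zeta,v]$. It also preserves $\nu_l$ for $l\ne j$, because $\nu_l$ has period $W_l$. Moreover $a_j$ is coprime to $W_j$, and $\ZZ[i]/(\bar\sigma_j)\cong\ZZ/W_j\ZZ$. So for each $v$ and $\sigma_j$ there is exactly one integer $h=h_j(v,\sigma_j)$ in $[0,W_j)$ with $\bar\sigma_j\mid v+ha_j$.

In \eqref{eq:step1}, replace $v$ by $v+h_1a_1+h_2a_2+h_3a_3$ and average over the integers $0\le h_j<W_j$. The sum over $v$ becomes
\[
\sum_v\EE_{\sigma_1,\sigma_2,\sigma_3}\Psi\Big(v+\sum_{j=1}^3h_j(v,\sigma_j)a_j\Big).
\]
As $W_j|a_j|\le\sqrt2\,V$, we may insert a factor $\psi_1(v/V)$, where $\psi_1\ge0$ is a fixed smooth function of compact support equal to $1$ on a large disc. Expand the factor $\psi$ of $\Psi$ into characters. For fixed $v$, each character is a product of functions of a single $\sigma_j$, and for $j=1,2,3$ the factor $G_j$ does not depend on $\sigma_j$. Hence \eqref{eq:box} with $d=3$ and H\"older's inequality give
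\begin{equation}\label{eq:step2}
S^{64}\ll\sideset{}{^*}\sum_\zeta\EE_{\boldsymbol\omega}\frac1{V^2}\sum_v\psi_1\Big(\frac vV\Big)\,\EE_{\sigma^{(0)},\sigma^{(1)}}\prod_{\iota\in\{0,1\}^3}G_0\big([\omega_0\zeta,v]+\mu_\iota|\zeta|^2\big),
\end{equation}
where
\[
\mu_\iota=\sum_{j=1}^3h_j\big(v,\sigma_j^{(\iota_j)}\big)\,[\omega_0,\omega_j]\,\frac{W'}{W_j}.
\]
The product in \eqref{eq:step2} consists of $32$ factors $g_\pm([\omega_0\zeta,v]+\lambda|\zeta|^2)$, where $g_+(n)=f_1(n/2)$, $g_-(n)=f_2(-n/2)$, and
\begin{equation}\label{eq:lambda}
\lambda=\pm W+2W'[\omega_0,\omega_l]+\mu_\iota\qquad\big(l\in\{1,3\},\ \iota\in\{0,1\}^3\big).
\end{equation}
These are integers of absolute value at most $6W$.

\medskip
\textit{Step 3: degenerate terms.} We show that the terms in which two of the $32$ numbers \eqref{eq:lambda} coincide contribute $O(1/K)$ to \eqref{eq:step2}.

A line meets a circle at most twice, so $\omega\mapsto[\omega_0,\omega]$ is at most two-to-one on $\Omega_0$. After discarding a proportion $O(1/K)$ of the $\boldsymbol\omega$, we may therefore assume that
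\[
[\omega_0,\omega_j]\ne0\quad(j=1,2,3),\qquad[\omega_0,\omega_1]-[\omega_0,\omega_3]\notin\{0,\pm W_0\}.
\]
Then the four numbers \eqref{eq:lambda} with a given $\iota$ are distinct.

Next discard the $v$ for which $p\mid[\omega_j\zeta,v]$ for some $j\in\{1,2,3\}$ and some $p\mid W_j$. This linear form in $v$ is non-zero modulo $p$, and $p>K^2$, so the cost is $O(J/K^2)$. For the remaining $v$, the map $\sigma_j\mapsto h_j(v,\sigma_j)$ is injective. Indeed, if two elements of $\Omega_j$ gave the same $h$, then some $p\mid W_j$ would divide $v+ha_j$, and hence would divide $[\omega_j\zeta,v]$.

Now consider two of the numbers \eqref{eq:lambda} whose indices $\iota$ differ in the $j$th place. The quantity $h_j(v,\sigma_j^{(1)})$ occurs in exactly one of them, with a non-zero coefficient. When the other variables are fixed, the two numbers thus agree for at most one of the $K$ values of $\sigma_j^{(1)}$. This proves the claim.

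\medskip
\textit{Step 4: the other terms.} The numbers \eqref{eq:lambda} depend only on $\boldsymbol\omega$, $\sigma^{(0)}$, $\sigma^{(1)}$ and the classes of $\zeta$ and $v$ modulo $W'$. Fix these data so that the numbers are distinct. Apply Lemma~\ref{lem:pencil} with $(\gamma,\delta)=(\zeta,v)$, $\omega=\omega_0$ and $H=O(W)$, taking for $\psi_\gamma$ the restriction of $\psi_1(v/V)$ to the chosen class. There are at most $W^4$ pairs of classes, so these terms contribute $\ll(WL)^{O(1)}\varepsilon^{1/12}$ to \eqref{eq:step2}.
\end{proof}

\subsection{Replacing the last two primes}

The coarse model is simple enough to be absorbed into the weights of Lemma~\ref{lem:pencil}.

\begin{proposition}\label{prop:second}
Let $f_3,f_4:\ZZ\to[-1,1]$ be supported on $[-N,N]$, with $\min(\|f_3\|,\|f_4\|)\ll\exp(-L^{9\eta})$. Then
\[
S(\vartheta_1^\flat,\vartheta_2^\flat,f_3,f_4)\ll\exp(-L^{3\eta}).
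\]
\end{proposition}

\begin{proof}
Let $E(z,w)$ be the indicator of the condition that no prime $p<Y$ with $p\nmid M$ divides $\Phi_1\Phi_2$. Since $k_j\mid M$ and $(y_j,M)=1$, we have $\vartheta_1^\flat(\Phi_1)\vartheta_2^\flat(\Phi_2)=bE$, where
\[
b(z,w)=\prod_{p<Y}\Big(\frac p{p-1}\Big)^2\ \prod_{j=1}^2\phi_j\Big(\frac{\Phi_j}N\Big)\one_{\Phi_j\equiv k_jy_j\ (\mathrm{mod}\ k_jM)}\ \kappa\Big(\frac{\Phi_j}{k_j}\Big),
\]
and the factors $\kappa$ are omitted if $q>\exp(L^{3\eta})$.

Let $E^+=\sum_{d\mid\Phi_1\Phi_2}\lambda_d^+$ be the upper bound sieve for $E$ of level $D=\exp(L^{8\eta})$. The sifting densities are at most $4/p$, so the fundamental lemma gives
\[
\sum_{|z|^2,|w|^2\le2N}(E^+-E)\ll N^2\exp(-L^{4\eta}).
\]
As $\nu\le W\le\exp(L^{2\eta})$, we may replace $E$ by $E^+$ in \eqref{eq:Snu} with an acceptable error.

Pass to the variables $(\gamma,\delta)$ of \eqref{eq:gamma}. Only $|\gamma|^2,|\delta|^2\le2N$ contribute. For fixed such $\gamma$, put
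\[
\psi_\gamma(\delta)=\psi(\delta/\sqrt N)\,\nu(z)\,b(z,w)\,E^+(z,w),
\]
with $\psi$ as in the previous proof. As functions of $\delta$, we have $\|\nu\|_A\le W^2$ and $\|E^+\|_A\le D^2$ by periodicity. Up to a constant factor $O(L)$, the function $\psi(\delta/\sqrt N)b$ is a sum of at most four terms. Each is the product of a bounded function of period $O(\exp(L^{3\eta}))$ and a smooth function of $\delta/\sqrt N$ with uniformly bounded support and derivatives. Here we use that the supports of the $\phi_j$ avoid $0$. Hence $\|\psi_\gamma\|_A\le D^3$.

Now apply Lemma~\ref{lem:pencil} with $H=D^3$, $\omega=1$, $(\lambda_1,\lambda_2)=(0,-1)$, $g_1(n)=f_3(n)$ and $g_2(n)=f_4(-n)$. The resulting bound is $(DL)^{O(1)}\exp(-L^{9\eta}/12)$, which is acceptable.
\end{proof}

\subsection{Applying the sieve}

\begin{proposition}\label{prop:sieve}
We have $S(\vartheta_1^\flat,\vartheta_2^\flat,\vartheta_3^\sharp,\vartheta_4^\sharp)\gg1/L$.
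\end{proposition}

\begin{proof}
Fix $\rho\in\Omega$, and regard
\[
\Pi(\zeta,w)=|\zeta|^2\prod_{j=1}^4\Phi_j(\rho\zeta,w)
\]
as a polynomial of degree $10$ in four integer variables. Let $\mathcal R$ be the set of classes of $(\zeta,w)$ modulo $M^2q$ such that
\begin{enumerate}
\item[(a)] $(\rho\zeta,w)\equiv(z_0,w_0)\pmod{M^2}$;
\item[(b)] $p\nmid\Pi(\zeta,w)$ for every $p\mid q$ with $p\nmid M$;
\item[(c)] $\chi(\Phi_j(\rho\zeta,w)/k_j)=-1$ for every $j$, if there is an exceptional character.
\end{enumerate}
Consider the $(\zeta,w)$ in these classes for which $(\rho\zeta,w)\in\sqrt N\,\mathcal O$ and $\Pi(\zeta,w)$ has no prime factor $p<Q$ with $p\nmid Mq$. For each of them, $\zeta$ is coprime to $W$ and all four factors in \eqref{eq:S} are at least $1$. All the other terms of \eqref{eq:S} are non-negative.

The region in question is an ellipsoid of volume $\asymp N^2/W$. By Lemma~\ref{lem:local} below and the fundamental lemma at level $N^{1/100}$, the number of such $(\zeta,w)$ is
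\[
\gg\frac{N^2}W\prod_{\substack{p<Q\\ p\nmid M}}\Big(1-\frac{10}p\Big)\gg\frac{N^2}{W(\log Q)^{10}}=\frac{N^2}{WL}.\qedhere
\]
\end{proof}

\subsection{Passing from the weighted sum to the count}

By Lemma~\ref{lem:models} and two applications of Proposition~\ref{prop:first}, after dividing each function by $O(L)$,
\[
S(\vartheta_1,\vartheta_2,\vartheta_3,\vartheta_4)-S(\vartheta_1^\flat,\vartheta_2^\flat,\vartheta_3,\vartheta_4)\ll L^4K^{-1/64}+(WL)^{O(1)}\exp(-cL^{3\eta})\ll L^{-2}.
\]
By Lemma~\ref{lem:models} and two applications of Proposition~\ref{prop:second}, we may then replace $\vartheta_3,\vartheta_4$ by $\vartheta_3^\sharp,\vartheta_4^\sharp$ with an error $O(L^{-2})$. Proposition~\ref{prop:sieve} gives
\begin{equation}\label{eq:lower}
S(\vartheta_1,\vartheta_2,\vartheta_3,\vartheta_4)\gg1/L.
\end{equation}

Let $\mathcal D$ be the set of quadruples counted in Theorem~\ref{thm:main}. A quadruple $x\in\mathcal D$ determines $|z|^2=x_1+x_2$ and $\bar zw\neq 0$, so it has at most $4\tau(x_1+x_2)$ preimages under $\Phi$ in $\ZZ[i]^2$. Thus \eqref{eq:Snu} and \eqref{eq:lower} give
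\[
\sum_{\substack{x\in\mathcal D\\ W\mid x_1+x_2}}\tau(x_1+x_2)\gg\frac{N^2}{WL^5}.
\]
We sum this over $W$. Since $\Sigma=\sum_{p\in\mathcal P}1/p\sim\frac\eta2\log L$, we have
\[
\sum_W\frac1W\ge\frac{(\Sigma-1)^{4J}}{(4J)!}\ge\Big(\frac\eta{10^4}\Big)^{4J}\ge L^{-O(1)}.
\]
Hence $\sum_{x\in\mathcal D}\tau(x_1+x_2)^2\gg N^2L^{-O(1)}$.

On the other hand, in the notation of Lemma~\ref{lem:param}, $x_1$ and $x_2$ are determined by $x_1$ and the divisor $x_1+x_2$ of $\mu^2+x_1^2$, and these together with $\mu$ determine $x$. As $|x_1|,|\mu|\le 2N$,
\[
\sum_{x\in\mathcal D}\tau(x_1+x_2)^4\le\sum_{0<\mu^2+x_1^2\le8N^2}\tau(\mu^2+x_1^2)^5\ll\sum_{n\le 8N^2}\tau(n)^6\ll N^2L^{63}.
\]
By Cauchy--Schwarz, $|\mathcal D|\gg N^2L^{-O(1)}$. This proves Theorem~\ref{thm:main}.\qed

\section{Local conditions}\label{sec:local}

It remains to supply the local densities used in Proposition~\ref{prop:sieve}, and to check the hypotheses of Theorem~\ref{thm:main} in the applications.

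\begin{lemma}\label{lem:local}
Let $\Pi$ and $\mathcal R$ be as in the proof of Proposition~\ref{prop:sieve}.
\begin{enumerate}
\item For every prime $p\nmid M$, the proportion of $(\zeta,w)$ modulo $p$ with $p\mid\Pi(\zeta,w)$ is at most $10/p<1/2$.
\item The proportion of classes modulo $M^2q$ which lie in $\mathcal R$ is $\gg\prod_{p\mid q,\ p\nmid M}(1-10/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
No rational prime divides $\rho$, so the bilinear form $[\rho\zeta,w]$ is non-zero modulo $p$. Up to sign, it is the part of $\Phi_1(\rho\zeta,w)$ and of $\Phi_2(\rho\zeta,w)$ which is linear in $w$. The forms $\Phi_3$ and $\Phi_4$ contain the term $|w|^2$. Thus $\Pi$ is a non-zero polynomial of degree $10$ modulo $p$. As $p>20$, this gives (1).

Since $\rho$ is invertible modulo $M$, condition (a) holds for a proportion $\gg1$ of the classes. This proves (2) if there is no exceptional character, so suppose there is one. As $N\to\infty$ we have $\beta\to1$, and hence $q\to\infty$. The conductor $q$ is squarefree apart from a factor dividing $8$, so its largest prime factor $p_*$ also tends to infinity. Thus $p_*\nmid M$, and $p_*\nmid W$ by the definition of $\mathcal P$. Write $\chi=\big(\frac\cdot{p_*}\big)\chi'$, where $\chi'$ has modulus $q/p_*$.

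Fix a class modulo $M^2q/p_*$ which satisfies (a), and satisfies (b) for $p\ne p_*$. On this class, each $\chi'(\Phi_j/k_j)$ is a constant $\pm1$. Condition (c) therefore prescribes the four Legendre symbols $\big(\frac{\Phi_j}{p_*}\big)$. We have
\[
\Phi_1=[z,w],\quad\Phi_2=[z,iz-w],\quad\Phi_3=[\gamma,\delta],\quad\Phi_4=[\gamma,i\gamma-\delta].
\]
So modulo $p_*$ the $\Phi_j$ have rank four, and are absolutely irreducible. They are pairwise non-proportional, so no product of a non-empty subset of them is a constant times a square. By the Lang--Weil bound \cite{LW54}, the Legendre symbol of each such product has mean $O(p_*^{-1/2})$. As $\rho$ is invertible modulo $p_*$, every pattern of four signs occurs, with $p_*\nmid\Pi$, for a proportion $1/16+O(p_*^{-1/2})$ of the classes modulo $p_*$. Part (2) follows from (1) and the Chinese remainder theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}]
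Take $m=1$ and $(k_1,\dots,k_4)=(\pm1,2,2,3)$. The primitive Descartes quadruple $(-1,2,2,3)$ corresponds to $y=(\mp1,1,1,1)$, so it verifies (ii) for every $M$.

For (1), take $k_1=1$ and a small box around the Descartes quadruple $\frac1{16}(2,2,3,15)$.

For (2), take $k_1=-1$ and a small box around $\frac1{30}(-11,21,24,28)$. This Descartes quadruple satisfies the inequalities for a root quadruple strictly, so they hold throughout the box. The primes obtained are large and not all equal, so the quadruples are primitive.

For (3), suppose that all entries of a primitive quadruple exceed $12$ in absolute value. Writing $12=d_1d_2d_3d_4$ with $d_j\mid x_j$, we see that $x_1x_2x_3x_4/12$ has at least four prime factors. So the saturation number is at least $4$. Conversely, let a polynomial vanish at all primitive Descartes quadruples $(p_1,2p_2,2p_3,3p_4)$. Apply Theorem~\ref{thm:main} to arbitrarily small boxes and let $N\to\infty$. The top homogeneous part of the polynomial then vanishes at every Descartes quadruple with positive entries, and so is divisible by the quadratic form defining \eqref{eq:descartes}. By induction on the degree, so is the polynomial itself. These quadruples are therefore Zariski dense in the cone.
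\end{proof}

\begin{thebibliography}{GLMWY03}

\bibitem[AW26]{AW26}
N.~Achenjang and K.~Woo.
\newblock Prime values of linear forms and a quadratic form: one proof and two arithmetic applications.
\newblock arXiv:2611.16062, 2026.

\bibitem[BGS10]{BGS10}
J.~Bourgain, A.~Gamburd, and P.~Sarnak.
\newblock Affine linear sieve, expanders, and sum-product.
\newblock {\em Invent. Math.}, 179:559--644, 2010.

\bibitem[Chu92]{Chu92}
F.~R.~K. Chung.
\newblock Subgraphs of a hypercube containing no small even cycles.
\newblock {\em J. Graph Theory}, 16:273--286, 1992.

\bibitem[Con10]{Con10}
D.~Conlon.
\newblock An extremal theorem in the hypercube.
\newblock {\em Electron. J. Combin.}, 17:R111, 2010.

\bibitem[Dob26]{Dob26}
J.~Dobrowolski.
\newblock Quadratic forms in prime variables with small off-diagonal ranks.
\newblock {\em J. Number Theory}, 278:527--546, 2026.

\bibitem[Erd37]{Erd37}
P.~Erd\H{o}s.
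\newblock On the sum and difference of squares of primes.
\newblock {\em J. London Math. Soc.}, 12:133--136, 1937.

\bibitem[Erd46]{Erd46}
P.~Erd\H{o}s.
\newblock On sets of distances of $n$ points.
\newblock {\em Amer. Math. Monthly}, 53:248--250, 1946.

\bibitem[FHRSS25]{FHRSS25}
E.~Fuchs, C.~Hsu, J.~Rickards, D.~Schindler, and K.~E. Stange.
\newblock Primes represented by shifted quadratic forms: on primitivity and congruence classes.
\newblock arXiv:2504.20289, 2025.

\bibitem[Fuc13]{Fuc13}
E.~Fuchs.
\newblock Counting problems in Apollonian packings.
\newblock {\em Bull. Amer. Math. Soc.}, 50:229--266, 2013.

\bibitem[GLMWY03]{GLMWY03}
R.~L. Graham, J.~C. Lagarias, C.~L. Mallows, A.~R. Wilks, and C.~H. Yan.
\newblock Apollonian circle packings: number theory.
\newblock {\em J. Number Theory}, 100:1--45, 2003.

\bibitem[Gre25]{Gre25}
B.~Green.
\newblock Quadratic forms in 8 prime variables.
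\newblock {\em Geom. Funct. Anal.}, 2025.

\bibitem[GS24]{GS24}
B.~Green and M.~Sawhney.
\newblock Primes of the form $p^2+nq^2$.
\newblock Preprint, 2024; to appear in {\em Acta Math.}

\bibitem[GT10]{GT10}
B.~Green and T.~Tao.
\newblock Linear equations in primes.
\newblock {\em Ann. of Math.}, 171:1753--1850, 2010.

\bibitem[GW10]{GW10}
W.~T. Gowers and J.~Wolf.
\newblock The true complexity of a system of linear equations.
\newblock {\em Proc. London Math. Soc.}, 100:155--176, 2010.

\bibitem[Hua38]{Hua38}
L.-K. Hua.
\newblock Some results in the additive prime-number theory.
\newblock {\em Quart. J. Math.}, 9:68--80, 1938.

\bibitem[IK04]{IK04}
H.~Iwaniec and E.~Kowalski.
\newblock {\em Analytic Number Theory}.
\newblock American Mathematical Society, 2004.

\bibitem[Iwa72]{Iwa72}
H.~Iwaniec.
\newblock Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form.
\newblock {\em Acta Arith.}, 21:203--234, 1972.

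\bibitem[Len23]{Len23}
J.~Leng.
\newblock Efficient equidistribution of nilsequences.
\newblock arXiv:2312.10772, 2023.

\bibitem[LSS24]{LSS24}
J.~Leng, A.~Sah, and M.~Sawhney.
\newblock Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm.
\newblock arXiv:2402.17994, 2024.

\bibitem[LW54]{LW54}
S.~Lang and A.~Weil.
\newblock Number of points of varieties in finite fields.
\newblock {\em Amer. J. Math.}, 76:819--827, 1954.

\bibitem[Pei26]{Pei26}
Z.~Pei.
\newblock Quadratic forms in seven prime variables.
\newblock arXiv:2612.23857, 2026.

\bibitem[Sar07]{Sar07}
P.~Sarnak.
\newblock Letter to J.~Lagarias on integral Apollonian packings, 2007.

\bibitem[Squ26]{Squ26}
{\em Sums of four squares of primes}.
\newblock arXiv:2612.18845, 2026.

\bibitem[Sta16]{Sta16}
K.~E. Stange.
\newblock The sensual Apollonian circle packing.
\newblock {\em Expo. Math.}, 34:364--395, 2016.

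\bibitem[TT21]{TT21}
T.~Tao and J.~Ter\"av\"ainen.
\newblock Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions.
\newblock arXiv:2107.02158, 2021.

\end{thebibliography}

\end{document}
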